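\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The Monopole Equation in $L^2$]{Global Wellposedness in the Critical Space\\ for the $2+1$ Dimensional Monopole Equation}
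\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The space-time monopole equation on $\R^{2+1}$ is $L^2$ critical, and is known to be locally wellposed in $H^s$ for $s>\frac14$. We show that all $L^2$ data, of any size, give rise to global solutions, and that in a triangular gauge the equation is globally wellposed in $L^2$. The proof uses no bilinear space-time estimates. It rests on a conserved energy, a maximum principle in the spectral parameter, and a removable singularity theorem on the space of timelike lines.
\end{abstract}
\subjclass[2020]{35L70, 70S15, 37K10}
\keywords{monopole, critical regularity, Lax pair, global wellposedness}
\maketitle

\section{Introduction}

We consider the Cauchy problem for the space-time monopole equation
\begin{equation}\tag{ME}
F_A=\ast D_A\phi
\end{equation}
on Minkowski space $\R^{2+1}$, with gauge group $SU(N)$. The unknown $U=(A_0,A_1,A_2,\phi)$ consists of a connection and a Higgs field with values in $\mathfrak{su}(N)$. Its Cauchy data at time $t$ are $u(t)=(A_1,A_2,\phi)(t)$, and we write $a=(A_1,A_2)$. The equation is due to Ward \cite{Ward89}, and \cite{DTU} is a survey. The symmetry $U\mapsto\lambda U(\lambda t,\lambda x)$ preserves the $L^2$ norm of the data, so the critical Sobolev exponent is $0$.

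Czubak \cite{Cz} proved local wellposedness in the Coulomb gauge for small data in $H^s$, $s>\frac14$, and named $s>0$ as the goal. Bournaveas and Candy \cite{BC} removed the smallness assumption by working in the Lorenz gauge, again locally in time and for $s>\frac14$. Tesfahun \cite{Te} obtained local wellposedness in the Fourier--Lebesgue spaces $\widehat{H^s_p}$ for $1<p\le2$, $s\ge\frac1p$, which approach the critical scaling as $p\to1$. To our knowledge $s>\frac14$ is still the best result on the $H^s$ scale. It is the limit of iteration methods for the null forms $Q_{\alpha\beta}$ in two dimensions \cite{Zhou}. Global solutions have been constructed by inverse scattering for more regular, integrable data. Dai, Terng and Uhlenbeck \cite{DTU} treat small data, and Wu \cite{Wu1,Wu2} treats large data for the related Ward equation when the eigenfunction has finitely many poles, none of them real.

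Here we reach the critical exponent, for all times and with no restriction on the size of the data. For a matrix $M$, let $M^+,M^d,M^-$ be its strictly upper triangular, diagonal and strictly lower triangular parts. We say that $U$ is in the \emph{triangular gauge} if
\begin{equation}\label{gauge}
(A_1+iA_2)^-=0,\qquad A_0=i(\phi^+-\phi^-).
\end{equation}
The corresponding phase space and energy are
\[
\X=\{u\in L^2(\R^2):(A_1+iA_2)^-=0\},\qquad
\E(u)=\int_{\R^2}|a|^2+|a^d|^2+2|\phi|^2\,dx .
\]
Note that $\E^{1/2}$ is a Hilbert norm equivalent to the $L^2$ norm.

A \emph{solution} on an interval $I\ni0$ is a distributional solution $U\in C(I,L^2_\loc)$. We call it \emph{admissible} if, for every compact interval $J\subset I$ and every disc $D$, it is a limit in $C(J,L^2(D))$ of solutions on $J\times D$, each of which belongs to $C(J,L^p(D))$ for some $p>2$. Thus limits of smooth solutions are admissible, and so is every solution in $C(I,H^s)$ with $s>0$, in any gauge.

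\begin{main}
The equation (ME) is globally wellposed in $L^2(\R^2)$ in the following sense.
\begin{itemize}
\item \textbf{(Global Existence)} For every $u_0\in L^2$ there is an admissible solution $U\in C(\R,L^2)$ with $u(0)=u_0$. If $u_0\in\X$, the solution can be taken in the triangular gauge. We then write $u(t)=S_tu_0$. This solution satisfies $\E(S_tu_0)=\E(u_0)$, and it is smooth if $u_0$ is smooth.
\item \textbf{(Uniqueness)} Two admissible solutions on $I$ with the same initial data differ by a gauge transformation $g:I\times\R^2\to SU(N)$ with $g(0)=1$ and $\nabla_{t,x}g\in C(I,L^2_\loc)$. If both are in the triangular gauge, they are equal.
\item \textbf{(Continuous Dependence on the Initial Data)} The maps $S_t$ form a group, and $(t,u_0)\mapsto S_tu_0$ is continuous from $\R\times\X$ to $\X$. It is also sequentially continuous for the weak topology of $\X$.
\end{itemize}
\end{main}

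For small data we can return to the Coulomb gauge. Let $\mathcal C$ be the space of data $u\in L^2$ with $\dv a=0$, modulo conjugation by constant elements of $SU(N)$.

\begin{cor}\label{coulomb}
There are $\epsilon>0$ and a continuous map $(t,u_0)\mapsto\Phi_t(u_0)\in\mathcal C$, defined for $t\in\R$ and $\|u_0\|_{L^2}\le\epsilon$, such that $\|\Phi_t(u_0)\|_{L^2}\lesssim\|u_0\|_{L^2}$ and the following holds. For every admissible solution with data $u_0$, $u(t)$ is gauge equivalent to $\Phi_t(u_0)$. If in addition $u\in C(I,L^2)$ and $\dv a=0$ on $I$, then $u(t)$ represents $\Phi_t(u_0)$.
\end{cor}

\begin{remark}
The solutions of \cite{Cz,BC,Te} lie in $C(I,L^p_\loc)$ for some $p>2$, by Sobolev embedding. Hence they agree with ours up to gauge, and in this sense they all continue to global $L^2$ solutions.
\end{remark}

\begin{remark}
Small $L^2$ data are gauge equivalent to small elements of $\X$ (Lemma \ref{smallgauge}). Large data can be made triangular as well, at the price of an explicit diagonal tail at infinity (Proposition \ref{largegauge}).
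\end{remark}

\begin{remark}
As in other low regularity results for integrable equations, such as \cite{KV,GL}, $S_t$ is the unique continuous extension of the smooth flow. We do not claim that it is uniformly continuous, that it preserves $H^s$ for small $s>0$, or that every solution in $C(I,L^2)$ is admissible. Corollary \ref{coulomb} gives no bound on $A_0$ in the Coulomb gauge.
\end{remark}

The proof follows the solution along timelike lines. The Cauchy data at any time define a holomorphic bundle over the space of these lines, and an ordinary differential equation along the lines identifies the bundles at different times. This is the twistor picture of Hitchin \cite{Hi} and Ward \cite{Ward89}. Our main observation is that the identification becomes unitary as the lines become null, at a rate controlled by $\|\phi\|_{L^1_tL^2_x}$ alone. By the maximum principle, this property determines the data at the later time up to gauge. We show that the property survives weak limits, even when energy concentrates. The flow is therefore weakly continuous, and time reversal then rules out any loss of energy.

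Two further ingredients have earlier sources. The gauge \eqref{gauge} is a Lorentzian relative of Yang's $R$ gauge \cite{Ya}. For conserved energies in the chiral formulations of (ME) \cite{MZ,Ward88}, see \cite{Ward88,IZ}. Smooth solutions are produced by loop group factorization, as in \cite{DTU} and in Mason's work \cite{Ma}. We feed that method with the holomorphic integrating factors of Eskin and Ralston \cite{ER} and Bohr and Paternain \cite{BP}.

Section \ref{prelim} fixes notation and lists the results we quote. Section \ref{closer} treats the Lax pair and gauge transformations. In Section \ref{system} we write (ME) in the triangular gauge and solve it for smooth data. In Section \ref{proof} we reduce the Main Theorem to Propositions \ref{rigid}--\ref{weak}, and then prove them.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We identify $x\in\R^2$ with $z=x_1+ix_2$. The letter $D$ denotes an open disc in this plane. The spectral parameter $\mu$ ranges over the unit disc $\DD$. We put $\DD_r=\{|\mu|<r\}$ and
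\[
\delta=1-|\mu|^2 .
\]
For matrices, $|M|$ is the Hilbert--Schmidt norm and $\|M\|$ the operator norm. We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, and $\X_\loc$ for the triangular data in $L^2_\loc$. Every invertible matrix factors uniquely and smoothly as $M=kb$, with $k$ unitary and $b$ upper triangular with positive diagonal. We write $k=k(M)$. A unitary matrix function $g$ acts by
\[
g\cdot(A_\alpha,\phi)=(gA_\alpha g^{-1}-\partial_\alpha g\,g^{-1},\ g\phi g^{-1}).
\]

\subsection{Results Used}
Besides standard real and complex analysis, we use the following.
\begin{itemize}
\item[(R1)] (Wente's inequality \cite{We,CLMS}.) On $\R^2$,
\[
\|\partial_1f\,\partial_2g-\partial_2f\,\partial_1g\|_{\dot H^{-1}}\lesssim\|\nabla f\|_2\|\nabla g\|_2 .
\]
\item[(R2)] (\cite{SU}.) $C^\infty(\overline D,SU(N))$ is dense in $H^1(D,SU(N))$.
\item[(R3)] (\cite{Gr}.) A holomorphic vector bundle over the Riemann sphere has holomorphic frames $\psi$ over $\{z\ne\infty\}$ and $\psi'$ over $\{z\neq0\}$ with $\psi=\psi'\diag(z^{n_1},\dots,z^{n_N})$, $n_j\in\mathbb Z$.
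\end{itemize}
Let $L^+$ be the group of smooth loops $S^1\to GL(N,\CC)$ that extend to holomorphic maps $\DD\to GL(N,\CC)$.
\begin{itemize}
\item[(R4)] (\cite[Theorem 1.3]{BP} for a Euclidean disc; see also \cite{ER}.) Let $\mathbb A(x,\xi)$ be a smooth matrix function on $\overline D\times S^1$ whose Fourier modes in $\xi$ of order less than $-1$ vanish. Then $(\xi\cdot\nabla+\mathbb A)\psi=0$ has a solution which is smooth on $\overline D\times S^1$ and satisfies $\psi(x,\cdot)\in L^+$ for all $x$.
\item[(R5)] (\cite[Theorem 8.1.1]{PS}.) Every smooth loop $\gamma$ in $GL(N,\CC)$ factors uniquely as $\gamma_u\gamma_+$, with $\gamma_u$ unitary, $\gamma_u(1)=1$ and $\gamma_+\in L^+$. The factors depend smoothly on $\gamma$.
\end{itemize}

\section{A Closer Look at the Monopole Equation}\label{closer}

\subsection{The Lax Pair and Timelike Lines}
In components, (ME) reads $D_0\phi=F_{12}$, $D_1\phi=F_{02}$, $D_2\phi=F_{10}$, where $D_\alpha\phi=\partial_\alpha\phi+[A_\alpha,\phi]$ and $F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta]$. In terms of
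\[
B=A_1+iA_2,\qquad Y=A_0+i\phi,
\]
it becomes
\begin{equation}\label{BY}
\begin{split}
\partial_tB&=2\partial_{\bar z}Y-[Y,B],\\
\partial_t(Y+Y^*)&=2\partial_zB+2\partial_{\bar z}B^*+[B,B^*]-[Y,Y^*].
\end{split}
\end{equation}
Put $X_1=\partial_t+2\mu\partial_z$ and $X_2=2\partial_{\bar z}+\mu\partial_t$. Comparing powers of $\mu$ shows that \eqref{BY} holds if and only if
\[
\LL_1=X_1+Y-\mu B^*\quad\text{and}\quad\LL_2=X_2+B-\mu Y^*
\]
commute for all $\mu$. We use two combinations of these operators. The first involves only the Cauchy data:
\[
L_\mu=\LL_2-\mu\LL_1=\ell_\mu+V_\mu,\qquad
\ell_\mu=2(\partial_{\bar z}-\mu^2\partial_z),\quad V_\mu=B-2i\mu\phi+\mu^2B^* .
\]
The second differentiates along a real timelike direction:
\begin{equation}\label{Tmu}
\TT_\mu=\LL_1+\frac{\bar\mu}{1+|\mu|^2}L_\mu=\partial_t+v\cdot\nabla+A_0+v\cdot a+i\sigma\phi .
\end{equation}
Here $v=2\mu/(1+|\mu|^2)$ is viewed as a vector in $\R^2$, and $\sigma=\delta/(1+|\mu|^2)\in[\delta/2,\delta]$.

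Both $X_1$ and $X_2$ annihilate
\begin{equation}\label{zeta}
\zeta=z-2\mu t+\mu^2\bar z=(z-tv)+\mu^2\overline{(z-tv)} .
\end{equation}
For fixed $\mu\in\DD$, the level sets of $\zeta$ are the lines with velocity $v$. Thus $Z=\{(\zeta,\mu)\}=\CC\times\DD$ is the space of timelike lines. For each $t$, the map $(x,\mu)\mapsto(\zeta,\mu)$ identifies $\R^2\times\DD$ with $Z$, and
\begin{equation}\label{jac}
\ell_\mu=2(1-|\mu|^4)\partial_{\bar\zeta},\qquad d^2\zeta=(1-|\mu|^4)\,dx .
\end{equation}
A function of $(x,\mu)$ is holomorphic on $Z$ exactly when it is annihilated by $\ell_\mu$ and by $\partial_{\bar\mu}$ at fixed $x$, since these two independent vector fields annihilate $\zeta$ and $\mu$.

Let $U\in C(I,L^2_\loc)$. For each $\mu$, $U$ is locally integrable on almost every line with velocity $v$. We define the \emph{transport} $P_t(\zeta,\mu)$ by $\TT_\mu P=0$, $P_0=1$. Since $A_0+v\cdot a$ is skew-Hermitian, $\log^+\|P_t^{\pm1}\|$ is at most $\delta$ times the time integral of $|\phi|$ along the line between $0$ and $t$. Label the lines by their position $x$ at time $t$. Minkowski's inequality gives, for measurable $K\subset\R^2$,
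\begin{equation}\label{logP}
\big\|\log^+\|P_t^{\pm1}\|\big\|_{L^2(K)}\le\delta\,\Big|\int_0^t\|\phi(s)\|_{L^2(K-(t-s)v)}\,ds\Big| .
\end{equation}

\subsection{Frames}
Let $u\in L^2(D)$ and let $O\subset\DD$ be open. A \emph{frame} for $u$ on $D\times O$ is an invertible matrix function $\psi$ such that $\mu\mapsto\psi^{\pm1}(\cdot,\mu)$ are holomorphic maps $O\to L^4(D)$ and
\begin{equation}\label{frame}
\ell_\mu\psi=-V_\mu\psi,\qquad\ell_\mu\psi^{-1}=\psi^{-1}V_\mu .
\end{equation}
By ellipticity $\psi^{\pm1}\in W^{1,4/3}_\loc\cap L^4$, so the product rule applies to any two such functions. In particular, if $\psi$ and $\psi'$ are frames for the same data, then $\psi^{-1}\psi'$ is holomorphic in $(\zeta,\mu)$.

\begin{lem}\label{frames}
For $0<r<1$ there is $\epsilon_r>0$, nonincreasing in $r$, with the following property. Let $u$ be $\mathfrak u(N)$-valued and compactly supported, with $\|u\|_2\le\epsilon_r$. For $|\mu|<r$ there is a unique $\psi\in1+L^4(\R^2)$ with $L_\mu\psi=0$. It is a frame on $D\times\DD_r$ for every $D$, and $\|\psi^{\pm1}-1\|_4\lesssim_r\|u\|_{4/3}$. If such data $u_n$ are supported in a fixed disc and $u_n\wto u$ in $L^2$, then $\psi_n^{\pm1}\to\psi^{\pm1}$ in $L^2_\loc$ for each $\mu$. If $u$ is traceless, then $\det\psi=1$.
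\end{lem}

We call $\psi$ the \emph{normalized frame} of $u$.

\begin{proof}
The inverse $K_\mu$ of $\ell_\mu$ is convolution with $(2\pi(z+\mu^2\bar z))^{-1}$. It maps $L^{4/3}$ to $L^4$, and as such it is bounded and holomorphic in $\mu\in\DD_r$. By Liouville's theorem, the equation for $\psi$ is equivalent to
\[
(1+K_\mu V_\mu)(\psi-1)=-K_\mu(V_\mu).
\]
For small $\epsilon_r$ a Neumann series solves it uniquely in $L^4$, holomorphically in $\mu$ and with the stated bound. In the same way we find $\tilde\psi\in1+L^4$ with $\ell_\mu\tilde\psi=\tilde\psi V_\mu$. Then $\tilde\psi\psi-1\in L^2+L^4$ is entire in $\zeta$, so $\tilde\psi=\psi^{-1}$.

If $u_n\wto u$, then $\psi_n-1$ is bounded in $L^4\cap W^{1,4/3}_\loc$, hence precompact in $L^2_\loc$. Every limit point of $\psi_n$ lies in $1+L^4$ and solves the limiting equation, so it equals $\psi$. The inverses are treated alike. If $u$ is smooth and traceless, $\det\psi$ is entire in $\zeta$ and tends to $1$ at infinity, so it equals $1$. Mollification gives the general case.
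\end{proof}

Now let $u^0$ and $u^1$ be data attached to the times $0$ and $T$. We view their frames $\psi^0,\psi^1$ as functions on $Z$, using the slices $t=0$ and $t=T$ respectively. Frames exist near every point, by Lemma \ref{frames} applied to $1_Du^j$ with $D$ small. Let $P$ be a matrix function on an open set $\Omega\subset Z$. We call $P$ an \emph{isomorphism from $u^0$ to $u^1$ on $\Omega$} if, near every point of $\Omega$,
\begin{equation}\label{iso}
P=\psi^1G(\psi^0)^{-1}\quad\text{with $G(\zeta,\mu)$ holomorphic and invertible.}
\end{equation}
The choice of frames is immaterial. Identities such as \eqref{iso} are meant for every $\mu$ and almost every $\zeta$. Likewise, $P_n\to P$ means that for every $\mu$ the convergence holds locally in measure in $\zeta$.

\subsection{Gauge Transformations}
Consider the closed subspaces
\[
\mathcal N_1=\{a\in L^2:B^-=0,\ \dv a^d=0\},\qquad\mathcal N_2=\{a\in L^2:\dv a=0\}.
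\]
On both of them $\|a\|_2\lesssim\|\curl a\|_{\dot H^{-1}}$. This is clear for $\mathcal N_2$. For $\mathcal N_1$ we use
\[
i\curl a=\partial_zB+\partial_{\bar z}B^*,\qquad\dv a=\partial_zB-\partial_{\bar z}B^*,
\]
which give $(i\curl a)^+=\partial_zB^+$ and $(i\curl a)^d=2\partial_zB^d$. For unitary $g$, the entries of $\curl(\nabla g\,g^{-1})$ are sums of Jacobians of entries of $g$ and $g^*$. So if $g\cdot a$ and $g'\cdot a'$ lie in the same $\mathcal N_j$, then (R1) yields
\begin{equation}\label{wente}
\begin{split}
\|g\cdot a-g'\cdot a'\|_2\lesssim{}&\|gag^{-1}-g'a'g'^{-1}\|_2\\
&+(\|\nabla g\|_2+\|\nabla g'\|_2)\|\nabla(g-g')\|_2 .
\end{split}
\end{equation}
In the rest of this section $\mu=0$, so frames solve $(2\partial_{\bar z}+B)\psi=0$ and depend only on $a$.

\begin{lem}\label{smallgauge}
There is $\epsilon_*>0$ such that, for every $\mathfrak u(N)$-valued $a$ with $\|a\|_2\le\epsilon_*$, there is a unitary $k$ with $\|\nabla k\|_2\lesssim\|a\|_2$ and $k^{-1}\cdot a\in\mathcal N_1$. If $a$ is traceless, $\det k=1$. If $a$ has compact support, we can take $k=k(\psi)$ with $\psi$ the normalized frame.
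\end{lem}

\begin{proof}
First let $a\in C_c^\infty$, and factor $\psi=kb$. Outside the support of $a$, $\psi$ is holomorphic and tends to $1$, so $\nabla k=O(|z|^{-2})$. The matrix $B$ of $k^{-1}\cdot a$ is $-2\partial_{\bar z}b\,b^{-1}$. It is upper triangular, and its diagonal is $-2\partial_{\bar z}\log b^d$ with $\log b^d$ real. Hence $k^{-1}\cdot a\in\mathcal N_1$. Now \eqref{wente} with $g'=1$, $a'=0$ gives
\[
\|\nabla k\|_2\le\|a\|_2+\|k^{-1}\cdot a\|_2\lesssim\|a\|_2+\|\nabla k\|_2^2 .
\]
Apply this to $sa$, $0\le s\le1$. The frames depend continuously on $s$ in $C^1_\loc$, and the decay of $\nabla k$ is uniform in $s$. So $\|\nabla k\|_2$ is continuous in $s$, and it vanishes at $s=0$. For small $\epsilon_*$ we conclude that $\|\nabla k\|_2\lesssim\|a\|_2$.

In general, approximate $a$ by cutting off and mollifying. A subsequence of the resulting $k_n$ converges almost everywhere, with $\nabla k_n$ converging weakly in $L^2$, and the limit has the required properties. The last two assertions follow from Lemma \ref{frames}.
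\end{proof}

\begin{prop}\label{largegauge}
For every $u\in L^2$ there is $k\in H^1_\loc(\R^2,SU(N))$ with $k^{-1}\cdot u\in\X_\loc$. Moreover, for $|z|>1$ we have $k=k'\Theta$, where
\[
\nabla k'\in L^2(|z|>1),\qquad\Theta=\diag\big((z/|z|)^{n_j}\big),\qquad n_j\in\mathbb Z,\quad\textstyle\sum n_j=0 .
\]
\end{prop}

\begin{proof}
The $L^2$ norm of a one-form is conformally invariant, so $a$ is an $L^2$ connection on the Riemann sphere. Cover the sphere by discs $D$, in the coordinate $z$ or $1/z$, on which $\|a\|_{L^2(D)}\le\epsilon_*/2$. Let $\psi_D$ be the normalized frame of $1_Da$. The transition functions between the $\psi_D$ are holomorphic and define a vector bundle. By (R3) we obtain $\psi$ on $\{z\ne\infty\}$ and $\psi'$ on $\{z\neq0\}$, locally of the form $\psi_DG$ with $G$ holomorphic and invertible, such that $\psi=\psi'\diag(z^{n_j})$. Their determinants are holomorphic and have no zeros. Therefore $\sum n_j=0$ and both determinants equal the same constant, which we normalize to $1$. Put $k=k(\psi)$ and $k'=k(\psi')$. Then $k=k'\Theta$.

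It remains to show that, near any $z_0\in D$, the factor $k(\psi_DG)$ is in $H^1$ and makes $a$ triangular. Take $\eta\in C_c^\infty$ equal to $1$ near $0$, and set
\[
\hat G(z)=1+\eta\big((z-z_0)/\rho\big)\big(G(z)G(z_0)^{-1}-1\big).
\]
For small $\rho$, the functions $\hat G^{\pm1}$ and $\nabla\hat G$ are bounded uniformly in $\rho$. The function $\hat\psi=\psi_D\hat G\in1+L^4$ solves $(2\partial_{\bar z}+\hat B)\hat\psi=0$ with
\[
\hat B=1_DB-2\psi_D(\partial_{\bar z}\hat G)\hat G^{-1}\psi_D^{-1}.
\]
Since $|\psi_D||\psi_D^{-1}|\in L^2(D)$, we have $\|\hat B\|_2\le\epsilon_*$ for small $\rho$. Write $G(z_0)=k_0b_0$. Near $z_0$ we have $\hat B=B$ and $k(\psi_DG)=k_0\,k(k_0^{-1}\hat\psi k_0)$. As $k_0^{-1}\hat\psi k_0$ is the normalized frame for $k_0^{-1}\hat Bk_0$, Lemma \ref{smallgauge} gives both claims.
\end{proof}

\section{The Monopole Equation in the Triangular Gauge as a Symmetric Hyperbolic System}\label{system}

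Condition \eqref{gauge} says that $B$ and $Y$ are upper triangular and that $Y^d$ is real. Such a $Y$ is determined by $Y+Y^*=2i\phi$. So \eqref{BY} is a closed evolution system for $(B,Y)$, with no constraints.

\begin{prop}\label{energy}
A smooth solution in the triangular gauge satisfies
\begin{equation}\label{cons}
\partial_te=4\re\partial_z\mathcal J,
\end{equation}
where $\mathcal J=\tr\big(B^+(Y^+)^*+2B^dY^d\big)$ and
\[
e=|B^+|^2+|Y^+|^2+2|B^d|^2+2|Y^d|^2=|a|^2+|a^d|^2+2|\phi|^2 .
\]
Two such solutions whose data agree for $|x-x_0|<R$ agree for $|x-x_0|+|t|<R$.
\end{prop}

\begin{proof}
The linear part of \eqref{BY} is
\[
\partial_tB=2\partial_{\bar z}Y,\qquad\partial_tY^+=2\partial_zB^+,\qquad\partial_tY^d=2\re\partial_zB^d,
\]
and it contributes the right side of \eqref{cons}. Next, $[Y,B]$ is strictly upper triangular, and $|Y^+|^2+2|Y^d|^2=\frac12|Y+Y^*|^2$. So the nonlinear terms contribute
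\[
-2\re\tr([Y,B]B^*)+\tr\big((Y+Y^*)([B,B^*]-[Y,Y^*])\big).
\]
This vanishes, because $\tr([Y,B]B^*)=\tr(Y[B,B^*])$ and $\tr((Y+Y^*)[Y,Y^*])=0$.

The right side of \eqref{cons} is the divergence of a vector of length $2|\mathcal J|\le e$. The difference of two solutions solves the linear system up to terms of order zero with locally bounded coefficients. Integration over cones and Gronwall's inequality give the last assertion.
\end{proof}

\begin{thm}\label{smooth}
Every smooth $u_0\in\X_\loc$ has a unique smooth solution on $\R^{2+1}$ in the triangular gauge. The solution maps $S_t$ form a group on $\X\cap C_c^\infty$ and preserve $\E$.
\end{thm}

\begin{proof}
By Proposition \ref{energy}, it suffices to find a solution in the region $|x|+|t|<R$ for every $R$. For $|\mu|=1$ and $\xi=i\mu$ we have
\[
L_\mu=2i\mu\,(\xi\cdot\nabla+\xi\cdot a-\phi).
\]
So (R4) gives a smooth $\psi_0(x,\mu)$ on $\{|x|\le R\}\times S^1$, with $\psi_0(x,\cdot)\in L^+$, which solves $L_\mu\psi_0=0$ for the data $u_0$. Since $\xi\cdot a-\phi$ is skew-Hermitian, $\psi_0^*\psi_0$ is constant on chords with direction $i\mu$.

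For $|x|+|t|<R$, define the loop
\[
\gamma(t,x,\mu)=\psi_0\big((x\cdot\mu-t)\mu,\mu\big).
\]
As $x\cdot\mu-t=\zeta/(2\mu)$ on $S^1$, we have $X_1\gamma=X_2\gamma=0$, and also $X_j(\gamma^*\gamma)=0$. By (R5), $\gamma^*\gamma=\psi^*\psi$ with $\psi$ smooth and $\psi(t,x,\cdot)\in L^+$. At $t=0$ we have $\psi^*\psi=\psi_0^*\psi_0$. Thus $\psi\psi_0^{-1}$ is a unitary loop in $L^+$, hence independent of $\mu$. After multiplying $\psi$ on the left by a unitary function of $x$, we have $\psi|_{t=0}=\psi_0$.

Let $M_j=-(X_j\psi)\psi^{-1}$. These loops have no negative Fourier modes. On $S^1$ the complex conjugate of $X_1$ is $\bar\mu X_2$, so $X_1(\psi^*\psi)=0$ gives $M_1=-\mu M_2^*$. It follows that
\[
M_1=Y-\mu B^*,\qquad M_2=B-\mu Y^*
\]
for smooth matrix functions $B,Y$ of $(t,x)$. The operators $\LL_j=\psi X_j\psi^{-1}$ commute, so we have a $\mathfrak u(N)$-valued solution $U$. Its data are $u_0$, because $V_\mu=-(\ell_\mu\psi_0)\psi_0^{-1}$ at $t=0$.

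To fix the gauge, solve $\partial_tP+YP=0$, $P(0)=1$, and factor $P=kb$. The first equation in \eqref{BY} gives $B=PB(0)P^{-1}-2\partial_{\bar z}P\,P^{-1}$. So the solution $k^{-1}\cdot U$, which has the same data, has
\[
Y=-\partial_tb\,b^{-1},\qquad B=bB(0)b^{-1}-2\partial_{\bar z}b\,b^{-1}.
\]
It is therefore in the triangular gauge. Its trace solves the system for $N=1$ with zero data, and so vanishes.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

\subsection{Set up and Results Needed}
Let $u^0,u^1\in L^2_\loc$ be attached to the times $0$ and $T$. A \emph{link} from $u^0$ to $u^1$ is an isomorphism $P$ on all of $Z$ such that, for every disc $D$,
\begin{equation}\label{bdry}
\int_D\log^+\|P^{\pm1}\|\,dx\to0\quad\text{as }|\mu|\to1 .
\end{equation}
Here $x$ is the position of the line at time $T$. We need three facts about links.

\begin{prop}\label{rigid}
Let $P$ and $P'$ be links from $u^0$ to $u$ and to $u'$, for the same $T$. Then $g=P'P^{-1}$, as a function of $(x,\mu)$ at time $T$, is unitary and independent of $\mu$. It belongs to $H^1_\loc$, and $u'=g\cdot u$.
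\end{prop}

\begin{prop}\label{adm}
The transport $P_T$ of an admissible solution is a link from $u(0)$ to $u(T)$.
\end{prop}

\begin{prop}\label{weak}
Let $U_n$ be smooth solutions on $\R^{2+1}$ with $\|u_n(t)\|_2^2\le E$ for all $n$ and $t$. Suppose that $T\ne0$, $u_n(0)\wto u^0$ and $u_n(T)\wto u^1$ in $L^2$. Then a subsequence of the transports from time $0$ to time $T$ converges to a link from $u^0$ to $u^1$.
\end{prop}

We first deduce the results of the introduction from these propositions.

\subsubsection{Uniqueness}
Let $U,U'$ be admissible with the same data, and put $g(t)=P'_tP_t^{-1}$ at $\mu=0$. Then $g(0)=1$ and $\det g=1$. By Propositions \ref{rigid} and \ref{adm}, $g(t)$ is unitary and $u'(t)=g(t)\cdot u(t)$. Since $\TT_0=\partial_t+Y$ and $\phi'g=g\phi$,
\[
\partial_tg=gY-Y'g=gA_0-A_0'g .
\]
Hence $U'=g\cdot U$ and $\nabla_{t,x}g\in C(I,L^2_\loc)$. In the triangular gauge, the transport at $\mu=0$ is upper triangular with positive diagonal. If both solutions are in this gauge, the unitary matrix $g$ has the same form, so $g=1$.

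\subsubsection{The flow on $\X$}
Let $u\in\X$, and choose $u_n\in\X\cap C_c^\infty$ with $u_n\wto u$. By Theorem \ref{smooth}, $S_tu_n$ is bounded in $L^2$ uniformly in $n$ and $t$. Proposition \ref{weak} gives a link from $u$ to any weak limit point of $S_Tu_n$. At $\mu=0$ this link is an invertible limit of upper triangular matrices with positive diagonal, so it has that form too. By Proposition \ref{rigid}, any two such limit points coincide, even if they come from different sequences $u_n$. We can therefore define $S_Tu\in\X$ by requiring
\begin{equation}\label{def}
S_Tu_n\wto S_Tu\quad\text{whenever }u_n\in\X\cap C_c^\infty,\ u_n\wto u .
\end{equation}

Since $S_tu_n$ again lies in $\X\cap C_c^\infty$, two applications of \eqref{def} give $S_sS_tu=S_{s+t}u$. Choosing $u_n\to u$ strongly gives $\E(S_tu)\le\E(u)$. The same inequality for $S_{-t}$ then shows that
\[
\E(S_tu)=\E(u).
\]

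The weak topology is metrizable on bounded sets, so a diagonal argument extends \eqref{def} to arbitrary sequences $u_n\wto u$ in $\X$. For a test function $f$, \eqref{BY} gives
\[
|\langle S_tu-S_su,f\rangle|\le C_f|t-s|\big(\E(u)^{1/2}+\E(u)\big),
\]
first for $u\in\X\cap C_c^\infty$ and then for all $u\in\X$. Consequently $S_{t_n}u_n\wto S_tu$ whenever $t_n\to t$ and $u_n\wto u$. If $u_n\to u$ strongly, then also $\E(S_{t_n}u_n)\to\E(S_tu)$, so $S_{t_n}u_n\to S_tu$ strongly. This proves continuous dependence.

In particular, $S_tu$, with $A_0$ given by \eqref{gauge}, is a limit of smooth solutions in $C(J,L^2)$ for every compact $J$. So it is an admissible solution. The finite speed of propagation in Proposition \ref{energy} passes to the limit. It shows that $S_tu$ is smooth when $u$ is smooth, and it extends $S_t$ to a continuous flow of admissible solutions on $\X_\loc$.

\subsubsection{Existence for arbitrary data}\label{arbitrary}
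Given $u_0\in L^2$, take $k$ from Proposition \ref{largegauge}. Let $\tilde U$ be the triangular solution with data $k^{-1}\cdot u_0$, and put $U=k\cdot\tilde U$. On a cylinder $J\times D$, approximate $\tilde U$ by smooth solutions $\tilde U_n$. By (R2), approximate $k$ in $H^1(D)$ by smooth maps $k_n$ into $SU(N)$. Then $k_n\cdot\tilde U_n\to U$ in $C(J,L^2(D))$. So $U$ is an admissible solution with data $u_0$.

To control $U$ at infinity, let $U'\in C(\R,L^2)$ be the triangular solution with data $1_{|z|>1}\,k'^{-1}\cdot u_0\in\X$. The gauge transformation $\Theta^{-1}$ is diagonal, independent of time and smooth for $z\neq0$, so it preserves \eqref{gauge}. Smooth approximation and finite speed of propagation give $\tilde U=\Theta^{-1}\cdot U'$ for $|z|>1+|t|$. In that region $U=k'\cdot U'$, with $\nabla k'\in L^2$. Hence $U\in C(\R,L^2)$. This completes the deduction of the Main Theorem.

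\subsubsection{Return to the Coulomb gauge: proof of Corollary \ref{coulomb}}
We use three observations.

(i) Every $a\in L^2$ has a gauge transform in $\mathcal N_2$ of no larger norm. As in \cite{DZ}, minimize $\|g\cdot a\|_2$. A minimizing sequence has $\nabla g_n$ bounded in $L^2$, so a minimizer exists. Its Euler--Lagrange equation is $\dv(g\cdot a)=0$.

(ii) If $a$ and $a'=g\cdot a$ are small and lie in $\mathcal N_2$, then $g$ is constant. Indeed $\nabla g=ga-a'g$, so $\triangle g=\nabla g\cdot a-a'\cdot\nabla g$, and (R1) gives $\|\nabla g\|_2\lesssim(\|a\|_2+\|a'\|_2)\|\nabla g\|_2$.

(iii) Suppose $u_n\to u$ in $L^2$, $g_n\cdot a_n\in\mathcal N_j$, and $\|\nabla g_n\|_2$ is small. Then $g_n\cdot u_n\to g\cdot u$ in $L^2$ along a subsequence, for some $g$. To see this, arrange that $g_n\to g$ almost everywhere and $\nabla g_n\wto\nabla g$. Then $g\cdot a\in\mathcal N_j$, and $\|\nabla(g_n-g)\|_2\le\|g_n\cdot a_n-g\cdot a\|_2+o(1)$. Now apply \eqref{wente} and absorb its last term.

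Given small $u_0$, take $k$ from Lemma \ref{smallgauge}. Let $\Phi_t(u_0)$ be the class of the transform of $S_t(k^{-1}\cdot u_0)$ provided by (i). Its norm is at most $C\|u_0\|_2$. As in Section \ref{arbitrary}, $k\cdot S_t(k^{-1}\cdot u_0)$ gives an admissible solution with data $u_0$. By uniqueness and (ii), $\Phi_t(u_0)$ is the only small Coulomb class gauge equivalent to $u(t)$, for any admissible solution with these data. Continuity of $\Phi$ follows from that of $S_t$ by applying (iii) before and after the flow.

Finally, let the solution be in the Coulomb gauge, with $u\in C(I,L^2)$. For small $\epsilon$, (ii) shows that $\|u(t)\|_2\le2C\epsilon$ forces $u(t)$ to represent $\Phi_t(u_0)$, and hence $\|u(t)\|_2\le C\epsilon$. By continuity this holds throughout $I$. \qed

\subsection{The Maximum Principle: Proof of Proposition \ref{rigid}}
By \eqref{iso}, locally $g=\psi'G\psi^{-1}$, where $\psi,\psi'$ are frames for $u,u'$ and $G$ is holomorphic and invertible. For fixed $(T,x)$, $\zeta$ is a polynomial in $\mu$. Hence $\mu\mapsto g^{\pm1}(\cdot,\mu)$ are holomorphic maps $\DD\to L^2(D)$ for every disc $D$. Their power series converge on $\DD$ for almost every $x$. It follows that the functions
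\[
\mu\mapsto\int_D\log^+\|g^{\pm1}(x,\mu)\|\,dx
\]
are continuous, nonnegative and subharmonic. By \eqref{bdry} they tend to $0$ as $|\mu|\to1$, so they vanish. Thus $\|g\|\le1$ and $\|g^{-1}\|\le1$, which means that $g$ is unitary. Then $g^{-1}=g^*$ is both holomorphic and antiholomorphic in $\mu$, and so is independent of $\mu$.

From \eqref{frame} we get $\ell_\mu g=gV_\mu-V'_\mu g$. Comparing the coefficients of $1,\mu,\mu^2$ gives $\nabla g=ga-a'g$ and $\phi'g=g\phi$. \qed

\subsection{Holomorphy of the Transport: Proof of Proposition \ref{adm}}
We begin with a compactness lemma, which is used again in the next subsection.

\begin{lem}\label{limit}
Let $\Omega$ be the set of lines with $|\mu|<r$ that meet $\{0\}\times D^0$ and $\{T\}\times D^1$. Suppose $u_n^j\wto u^j$ in $L^2(D^j)$ and $\|u_n^j\|_{L^2(D^j)}\le\epsilon_r$ for $j=0,1$. Let $P_n$ be isomorphisms from $u_n^0$ to $u_n^1$ on $\Omega$, with $\log^+\|P_n^{\pm1}\|$ bounded in $L^1(\Omega)$. Then a subsequence converges to an isomorphism from $u^0$ to $u^1$ on $\Omega$.
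\end{lem}

\begin{proof}
Let $\psi_n^j$ be the normalized frame of $1_{D^j}u_n^j$. Then $G_n=(\psi_n^1)^{-1}P_n\psi_n^0$ is holomorphic on $\Omega$. The plurisubharmonic functions $\log^+\|G_n^{\pm1}\|$ are bounded in $L^1(\Omega)$, hence locally uniformly bounded. By Montel's theorem, a subsequence of $G_n$ converges locally uniformly to an invertible holomorphic matrix. The frames converge by Lemma \ref{frames}.
\end{proof}

Condition \eqref{bdry} follows from \eqref{logP}. So we only have to prove that the transport is an isomorphism near each line.

\emph{Step 1: solutions in $C(J,L^p(D))$ with $2<p<\infty$.} We consider lines that stay in $D$ between the times $0$ and $T$. Isomorphisms can be composed, so it suffices to treat short segments lying over a neighborhood of a point $x_0\in D$.

Fix $r<1$. Take $\eta\in C_c^\infty(D)$ with $0\le\eta\le1$ and $\eta=1$ near $x_0$. If its support is small, then $\eta u(t)$ is small in $L^2\cap L^p$ for all $t\in J$. The operator $K_\mu\eta V_\mu(t)$ then has small norm on $L^4$, $L^p$ and $L^\infty$ for $|\mu|<r$. Let $\psi(t)$ be the normalized frame of $\eta u(t)$. The functions $\psi^{\pm1}$ are bounded and continuous in $(t,x)$, and $\nabla\psi(t)$ is bounded in $L^p$ by the Calder\'on--Zygmund inequality.

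For the time derivative we use
\begin{equation}\label{diff}
\big(1+K_\mu\eta V_\mu(t)\big)\big(\psi(t)-\psi(s)\big)=-K_\mu\big(\eta\,(V_\mu(t)-V_\mu(s))\,\psi(s)\big).
\end{equation}
By \eqref{BY},
\[
V_\mu(t)-V_\mu(s)=\partial_1f_1+\partial_2f_2+f_0,\qquad\|(f_1,f_2)\|_{L^p(D)}+\|f_0\|_{L^{p/2}(D)}\lesssim|t-s| .
\]
Multiplication by $\eta\psi(s)\in W^{1,p}\cap L^\infty$ preserves this form and makes the supports compact. The operators $K_\mu\partial_j$ are bounded on $L^p$. Also $K_\mu$ maps $L^{2p/(p+2)}$ to $L^p$, and $2p/(p+2)\le p/2$. So \eqref{diff} gives $\|\psi(t)-\psi(s)\|_p\lesssim|t-s|$. We conclude that $\psi^{\pm1}\in W^{1,p}\cap L^\infty$ on $J\times D$, uniformly and holomorphically in $\mu\in\DD_r$.

Where $\eta=1$ we have
\[
\psi^{-1}\circ L_\mu\circ\psi=\ell_\mu,\qquad\psi^{-1}\circ\LL_1\circ\psi=X_1+\Xi,
\]
with $\Xi=\psi^{-1}(\LL_1\psi)\in L^p_{t,x}$ holomorphic in $\mu$. The terms of the identity $[\LL_1,L_\mu]=0$ lie in $H^{-1}+L^1$, so they can be multiplied by $\psi^{\pm1}\in H^1\cap L^\infty$. After conjugation the identity reads $\ell_\mu\Xi=0$. Hence $\Xi$ is holomorphic in $(\zeta,\mu)$ for almost every $t$, and its local supremum in $(\zeta,\mu)$ is integrable in $t$. By \eqref{Tmu},
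\[
\psi^{-1}\circ\TT_\mu\circ\psi=\partial_t+v\cdot\nabla+\Xi .
\]
For each $\mu$, $\psi$ is absolutely continuous on almost every line with velocity $v$. So the transport from time $s$ to time $t$ is $\psi(t)G\psi(s)^{-1}$, where $\partial_tG=-\Xi G$ at fixed $(\zeta,\mu)$ and $G|_{t=s}=1$. This $G$ is holomorphic and invertible, as required.

\emph{Step 2: admissible solutions.} Given a line, choose a cylinder containing its segment between the times $0$ and $T$. Let $U_n\to U$ on this cylinder as in the definition of admissibility. Since the convergence is strong, the hypotheses of Lemma \ref{limit} hold for small discs about the two endpoints and large $n$, by Step 1 and \eqref{logP}. For each $\mu$, the integral of $|U_n-U|$ along the segments tends to $0$ in $L^2(d^2\zeta)$. So the transports of $U_n$ converge to that of $U$, which is therefore an isomorphism near the given line. \qed

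\subsection{Concentration of Energy: Proof of Proposition \ref{weak}}
Lemma \ref{limit} says nothing about lines through a point where energy concentrates. We will show that, in many directions, a thin cone issuing from such a point carries little energy at most scales. Along these directions the transport grows too slowly to create a pole.

\subsubsection{Energy in thin cones}
For $t\ne0$ put
\[
\rho(t)=\frac{\delta^2|t|}{20},\qquad\omega(t,\mu)=\frac1\delta\int_{|\zeta|\le\rho(t)}|u(t,x)|^2\,dx .
\]

\begin{lem}\label{cones}
$\displaystyle\int_\DD\omega(t,\mu)\,\frac{d^2\mu}\delta\lesssim\|u(t)\|_2^2$, with an absolute constant.
\end{lem}

\begin{proof}
Fix $y=z/t$. Let $f(\mu)=\zeta/t=y-2\mu+\mu^2\bar y$ and $\mathcal S=\{\mu\in\DD:|f(\mu)|\le\delta^2/20\}$. By Fubini's theorem it is enough to bound $\int_{\mathcal S}\delta^{-2}d^2\mu$ uniformly in $y$.

By \eqref{zeta}, $|f|\ge\delta|y-v|$. So on $\mathcal S$ we have $|y-v|\le\delta/20$ and $|y|\le21/20$. Since $f'=-2\sigma+2\mu\overline{(y-v)}$, it follows that $0.9\,\delta\le|f'|\le2.1\,\delta$ on $\mathcal S$. In the identity
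\[
(f')^2-4\bar yf=4(1-|y|^2)
\]
we have $|4\bar yf|\le0.21\,\delta^2$. Hence on $\mathcal S$ both $\delta^2$ and $|f'|^2$ are comparable to $\lambda=|1-|y|^2|$, and $|f|\lesssim\lambda$. As $f$ is at most two-to-one,
\[
\int_{\mathcal S}\delta^{-2}\,d^2\mu\lesssim\lambda^{-2}\int_{\mathcal S}|f'|^2\,d^2\mu\le2\lambda^{-2}|f(\mathcal S)|\lesssim1 .\qedhere
\]
\end{proof}

\subsubsection{Growth along a thin cone}
Fix a radial $\chi\in C_c^\infty(|\zeta|<1)$ with $\chi\ge0$, $\int\chi=1$, and $\chi>0$ for $|\zeta|\le\frac34$. Write $\langle h\rangle_\rho=\int h(\zeta)\chi_\rho(\zeta)\,d^2\zeta$, where $\chi_\rho=\rho^{-2}\chi(\cdot/\rho)$.

\begin{lem}\label{growth}
Let $U$ be a smooth solution with $\|u(t)\|_2^2\le E$, and fix $\mu$. Let $\Psi$ be a smooth invertible solution of $L_\mu\Psi=\TT_\mu\Psi=0$ for $0\le t\le t_1$, $|\zeta|<\rho_0$. Put $h=\frac12\log(|\Psi|^2+|\Psi^{-1}|^2)$. If $0<\tau<t_2\le t_1$ and $\rho(t_2)<\rho_0$, then
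\[
\langle h(0)\rangle_{\rho(\tau)}\le\langle h(t_1)\rangle_{\rho(t_2)}+C_0\int_\tau^{t_2}\big(\omega^{1/2}+\omega\big)\frac{dt}t+C(E,\mu,t_1,t_2),
\]
where $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
We work in the coordinates $(t,\zeta)$. The symbols $\partial,\bar\partial,\nabla,\triangle$ refer to $\zeta$. Regard $W=(\Psi,\Psi^{-1})$ as a nonvanishing vector, so that $h=\log|W|$. By \eqref{Tmu} and \eqref{jac},
\[
|\partial_th|\le\delta|\phi|,\qquad|\bar\partial W|\le\beta|W|,\qquad\beta=\frac{|V_\mu|}{2(1-|\mu|^4)},
\]
and
\begin{equation}\label{sizes}
\int_{|\zeta|\le\rho(t)}\beta^2\,d^2\zeta\lesssim\omega,\qquad\int_{|\zeta|\le\rho(t)}|\phi|^2\,d^2\zeta\lesssim\delta^2\omega .
\end{equation}
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{dt}
t\,\langle|\partial_th|\rangle_{\rho(t)}\lesssim\omega^{1/2},\qquad\langle|\partial_th|\rangle_\rho\lesssim E^{1/2}\rho^{-1}\quad(0<\rho<\rho_0).
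\end{equation}

Next we show that $h$ is almost subharmonic. Put $\alpha=W^*\bar\partial W/|W|^2$ and $\alpha'=W^*\partial W/|W|^2$. Differentiation gives the following form of the Chern--Weil formula for a line subbundle:
\[
\partial\bar\partial\log|W|^2=2\re\partial\alpha+\Big(\frac{|\partial W|^2}{|W|^2}-|\alpha'|^2\Big)-\Big(\frac{|\bar\partial W|^2}{|W|^2}-|\alpha|^2\Big).
\]
The first bracket is nonnegative, the second is at most $\beta^2$, and $|\alpha|\le\beta$. So for every test function $\kappa\ge0$,
\begin{equation}\label{subh}
\int h\,\triangle\kappa\,d^2\zeta\ge-2\int\big(|\nabla\kappa|\beta+\kappa\beta^2\big)\,d^2\zeta .
\end{equation}

Take $\kappa_\rho(\zeta)=\int_{|\zeta|/\rho}^\infty s\chi(s)\,ds$. This function is smooth, nonnegative and supported in $|\zeta|<\rho$. The norms $\|\kappa_\rho\|_\infty$ and $\|\nabla\kappa_\rho\|_2$ do not depend on $\rho$. Moreover $\nabla\kappa_\rho=-\zeta\chi_\rho$, so $\triangle\kappa_\rho=\rho\,\partial_\rho\chi_\rho$. From \eqref{sizes}--\eqref{subh} we obtain
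\[
t\frac d{dt}\langle h(t)\rangle_{\rho(t)}=t\langle\partial_th\rangle_{\rho(t)}+\int h\,\triangle\kappa_{\rho(t)}\,d^2\zeta\ge-C_0\big(\omega^{1/2}+\omega\big).
\]
Divide by $t$ and integrate from $\tau$ to $t_2$. To finish, use the second bound in \eqref{dt} on $[0,\tau]$ with radius $\rho(\tau)$, and on $[t_2,t_1]$ with radius $\rho(t_2)$. The resulting errors are $O(E^{1/2}\delta^{-2})$ and $O(E^{1/2}t_1/\rho(t_2))$.
\end{proof}

\subsubsection{Convergence away from the concentration points}
Let $P_n$ be the transport of $U_n$ from time $0$ to time $T$. It is a link by Proposition \ref{adm}. Pass to a subsequence along which the measures $|u_n(0)|^2dx$ and $|u_n(T)|^2dx$ converge weak-$*$. Let $\Sigma_r\subset\{0,T\}\times\R^2$ be the finite set of points at which the limit measures have an atom of mass at least $\epsilon_r^2$.

The lines through a point $q$ form the complex curve $\Gamma_q=\{(\zeta(q,\mu),\mu):\mu\in\DD\}$. Two such curves meet at most once. By \eqref{logP}, Lemma \ref{limit} and a diagonal argument, we may assume that $P_n\to P$, where for every $r<1$ the limit $P$ is an isomorphism from $u^0$ to $u^1$ on
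\[
(\CC\times\DD_r)\setminus\bigcup_{q\in\Sigma_r}\Gamma_q .
\]
For each $\mu$ this omits only finitely many $\zeta$. Fatou's lemma and \eqref{logP} give \eqref{bdry}.

We claim that, for each $q\in\Sigma_r$, $P$ is an isomorphism near all but finitely many points of $\Gamma_q\cap(\CC\times\DD_r)$. Granting this, the matrices $G^{\pm1}$ in \eqref{iso} have only isolated singularities. These are removable by Hartogs' theorem, and the proposition follows. In proving the claim we are free to increase $r$.

\subsubsection{Removal of the singularities}
Translate $q$ to the origin of space-time. This changes $\zeta$ by a polynomial in $\mu$, and now $\Gamma_q=\{\zeta=0\}$. Let $t=t_1$ be the other of the two time slices. We assume $t_1>0$. If $t_1<0$, the same argument, including Lemma \ref{growth}, applies with $|t|$ as the time variable. Let $Q_n$ be the transport from time $t_1$ to time $0$. It is $P_n$ or $P_n^{-1}$, and we denote its limit by $Q$.

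Let $\omega_n$ be the function $\omega$ for $U_n$. Put $\tau_j=t_1\exp(-j)$ and
\[
\Lambda(\mu)=\liminf_{j\to\infty}\ \liminf_{n\to\infty}\ \frac1j\int_{\tau_j}^{t_1}\omega_n(t,\mu)\,\frac{dt}t .
\]
By Lemma \ref{cones} and Fatou's lemma, $\int_\DD\Lambda\,\delta^{-1}d^2\mu\lesssim E$. On the other hand $\int_\DD\delta^{-1}d^2\mu=\infty$. So, however large $E$ is, the set
\[
\mathcal G=\{\mu\in\DD:C_0(\Lambda^{1/2}+\Lambda)<\tfrac14\}
\]
has positive measure. Increase $r$ so that $\mathcal G\cap\DD_r$ has positive measure. Let $O_*$ be $\DD_r$ with the finitely many values of $\mu$ removed at which $\Gamma_q$ meets another curve $\Gamma_{q'}$, $q'\in\Sigma_r$. The set $O_*$ is connected.

Let $\mu_0\in O_*$. The line $(0,\mu_0)$ crosses $t=t_1$ at a point outside $\Sigma_r$. Choose a disc $D$ about this point with $\|u_n(t_1)\|_{L^2(D)}\le\epsilon_r$ for large $n$. Let $\psi_n\to\psi$ be the normalized frames of $1_Du_n(t_1)$. Let $\tilde\psi$ be a frame near the origin for the weak limit of $u_n(0)$. For small $\rho_0$ and a small disc $O\ni\mu_0$, the matrix
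\[
G=\tilde\psi^{-1}Q\psi
\]
is holomorphic and invertible on $\{0<|\zeta|<\rho_0\}\times O$.

Fix $\mu\in\mathcal G\cap O$, if there is one. Solve $\TT_\mu\Psi_n=0$ for $|\zeta|<\rho_0$ with $\Psi_n(t_1)=\psi_n$. The frame $\psi_n$ is smooth in $D$, and $\TT_\mu$ commutes with $L_\mu$. So $\Psi_n$ satisfies the hypotheses of Lemma \ref{growth}. The terms $\langle h_n(t_1)\rangle_{\rho(t_2)}$ are bounded in $n$ by Lemma \ref{frames}, and $\Psi_n(0)=Q_n\psi_n\to\tilde\psi G$ in measure. Write $\rho_j=\rho(\tau_j)$, so that $j=\log(1/\rho_j)+O(1)$. By Lemma \ref{growth}, the Cauchy--Schwarz inequality in $t$, and Fatou's lemma,
\[
\big\langle\log^+\|(\tilde\psi G)^{\pm1}\|\big\rangle_{\rho_j}\le\tfrac14\log(1/\rho_j)+O(1)
\]
for infinitely many $j$. Since $\tilde\psi^{\pm1}\in L^4$, Jensen's inequality gives
\[
\big\langle\log^+\|\tilde\psi^{\pm1}\|\big\rangle_\rho\le\tfrac14\log\big(1+\langle\|\tilde\psi^{\pm1}\|^4\rangle_\rho\big)\le\tfrac12\log(1/\rho)+O(1)
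\]
as $\rho\to0$. Therefore, for infinitely many $j$,
\begin{equation}\label{nopole}
\big\langle\log^+\|G^{\pm1}\|\big\rangle_{\rho_j}\le\tfrac34\log(1/\rho_j)+O(1).
\end{equation}

Apply the mean value inequality to $\log^+\|G^{\pm1}\|$ on discs of radius $\rho_j/4$ centered on the circle $|\zeta|=\rho_j/2$. By \eqref{nopole}, $\|G^{\pm1}\|$ is bounded on these circles by a fixed power of $1/\rho_j$. So $G^{\pm1}(\cdot,\mu)$ has at worst a pole at $\zeta=0$. A pole would make the left side of \eqref{nopole} at least $\log(1/\rho_j)-O(1)$. Hence the singularity is removable for every $\mu\in\mathcal G\cap O$.

The negative Laurent coefficients of $G^{\pm1}$ in $\zeta$ are holomorphic functions of $\mu\in O$. If $\mu_0$ is a density point of $\mathcal G$, they vanish on a set of positive measure, and so vanish identically. Thus the set of $\mu_0\in O_*$ such that $Q$ is an isomorphism near $(0,\mu_0)$ is nonempty. It is open by definition. It is closed in $O_*$ by the identity theorem, applied to the same coefficients. So it is all of $O_*$. This proves the claim, and with it Proposition \ref{weak} and the Main Theorem. \qed

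\end{document}
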